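\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ord}{ord}

\title[The discriminant of a Lagrangian fibration with a section]{A sharp bound for the discriminant of a Lagrangian fibration with a section}
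\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Lagrangian fibration with a section on an irreducible holomorphic symplectic manifold of dimension $2n$ has at most $6(n+3)$ singular fibres over a general line of the base. We make no assumption on the deformation type, on the polarization or on the singular fibres. The bound is attained in every dimension. We show that equality determines the class of the section and, up to a rescaling of the variable, the Riemann--Roch polynomial.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the number of singular fibres of a Lagrangian fibration. An elliptic K3 surface has at most $24$ of them. In higher dimension, let $\pi\colon X\to\PP^n$ be a Lagrangian fibration of an irreducible holomorphic symplectic (IHS) manifold of dimension $2n$, and let $\Delta\subset\PP^n$ be the divisorial part of the set of critical values, with its reduced structure. Then $\deg\Delta$ counts the singular fibres over a general line $B\subset\PP^n$. A finer invariant is the \emph{ramification}
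\[
\kappa(\pi)=\sum_{b\in B\cap\Delta}\rk(T_b-1),
\]
where $T_b$ is the local monodromy on the first homology of a smooth fibre. The problem is to find the optimal upper bound for these numbers in terms of $n$.

The study of $\deg\Delta$ was begun by Sawon \cite{Saw08}, who expressed it through a characteristic number of $X$ under a hypothesis on the singular fibres. Ehrhard generalized this formula, see \cite[\S 2.3]{FWZb}. In general it computes a weighted degree, in which the polarization enters the denominators of the weights. Fu--Wang--Zheng \cite{FWZa} proved that $\kappa(\pi)\le 12n+11$ if $n\ge5$ and $X$ is projective of Picard number two, by intersection theory on a compactified moduli space of abelian varieties. This is the best bound we know of in arbitrary dimension. For sixfolds with $b_2=23$ they obtained $\kappa(\pi)\le36$ by using curves of genus three \cite[Proposition 3.1]{FWZb}. On the other hand, the compactified Jacobians of curves of genus $n$ on a general K3 surface give $\deg\Delta=6n+18$.

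We prove that $6n+18$ is the optimal bound for fibrations with a section, in every dimension. The proof combines the indeterminacy of multiplication by two along the fibres with the Hodge--Riemann relations on $H^{2n}(X)$. The section is used in an essential way, and we do not prove the bound for fibrations without a section.

\subsection{Contents of the paper}
Throughout, $n\ge2$ and sections are holomorphic. The image of a section is a Lagrangian plane $P\cong\PP^n$. We write $\ell\in H^2(X,\QQ)$ for the class dual to a line of $P$ under the Beauville--Bogomolov--Fujiki form $q$. In Section \ref{sec:prelim} we collect the results that we quote, we recall the constant $r_X>0$ attached to $c_2(X)$, and we reduce to Picard number two.

In Section \ref{sec:doubling} we write both $r_X$ and $q(\ell)$ as sums of local terms along subvarieties of codimension two. Neither sum alone counts the singular fibres, but their product bounds the count.

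\begin{theorem}\label{thm:product}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration with a section on an IHS manifold. Then
\[
\kappa(\pi)^2\le -288\,r_X\,q(\ell).
\]
\end{theorem}

The proof is in Section \ref{sec:proofproduct}. In Section \ref{sec:class} we compare $[P]$ with a class built from the square root of the Todd class, and we obtain our main result.

\begin{theorem}\label{thm:main}
Let $\pi\colon X\to\PP^n$ be a Lagrangian fibration with a section on an IHS manifold. Then
\[
\deg\Delta\le\kappa(\pi)\le6(n+3).
\]
\end{theorem}

The proof is in Section \ref{sec:proofmain}. Finally, in Section \ref{sec:app} we check that the bound is attained for every $n$, we improve it for manifolds of Kummer type, and we study the case of equality.

\begin{theorem}\label{thm:equality}
In the setting of Theorem \ref{thm:main}, assume that $\kappa(\pi)=6(n+3)$, and put $\epsilon=4r_X/(n+3)$. Then $[P]$ is the component in $H^{2n}(X,\QQ)$ of $e^{\epsilon\ell}\td_X^{1/2}$, and every line bundle $M$ on $X$ satisfies
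\[
\chi(X,M)=\binom{q(M)/(2\epsilon)+n+1}{n}.
\]
\end{theorem}

The proof is in Section \ref{sec:proofequality}. For manifolds of K3$^{[n]}$ type $\epsilon=1$, and the formula for $[P]$ is the one conjectured by Song and proved, for primitive line classes, by Oberdieck \cite{Obe}.

\section{Preliminaries}\label{sec:prelim}

Section \ref{sec:coh} concerns the cohomology of an IHS manifold $X$ of dimension $2n$. Section \ref{sec:fib} concerns singular fibres and deformations of Lagrangian fibrations.

\subsection{The cohomology of IHS manifolds}\label{sec:coh}

\subsubsection{Fujiki constants}
We refer to \cite{Huy} for the following facts. There are positive constants $C(1)$ and $C(c_2)$ and a polynomial $\mathrm{RR}$ such that
\[
\int_Xx^{2n}=C(1)q(x)^n,\qquad \int_Xc_2(X)x^{2n-2}=C(c_2)q(x)^{n-1},\qquad \int_Xe^x\td_X=\mathrm{RR}(q(x))
\]
for all $x\in H^2(X,\RR)$. The class $\td_X$ has components only in degrees divisible by four, and $\int_X\td_X=n+1$. As in \cite[\S3]{Bec1} we set
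\[
r=r_X=\frac{(2n-1)\,C(c_2)}{24\,C(1)}.
\]
Let $\sigma$ be a symplectic form and put $\Theta=(\sigma\bar\sigma)^{n-1}$. For $x$ of type $(1,1)$ and $y=\sigma+\bar\sigma$, the first relation gives $\int x^2y^{2n-2}=C(1)q(x)q(y)^{n-1}/(2n-1)$. Comparing with the second one, we see that $\sigma$ can be scaled so that
\begin{equation}\label{eq:norm}
\int_Xx\,x'\,\Theta=q(x,x')\quad\text{for }x,x'\in H^{1,1}(X),\qquad\qquad\int_Xc_2(X)\,\Theta=24r.
\end{equation}
For a subvariety $Z\subset X$ of codimension two we put $\vol(Z)=\int_Z\Theta\ge0$.

\subsubsection{The Looijenga--Lunts--Verbitsky algebra}
For $x\in H^2(X,\RR)$ let $e_x$ be the cup product with $x$. If $q(x)\ne0$, then $e_x$ satisfies hard Lefschetz and has a dual operator $\Lambda_x$. By \cite{LL,Ver}, these operators generate a Lie algebra $\mathfrak g$ isomorphic to the orthogonal Lie algebra of a quadratic space $\RR\alpha\oplus H^2(X,\RR)\oplus\RR\beta$. On this space, for $y\in H^2(X,\RR)$,
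\[
e_x\alpha=x,\qquad e_xy=q(x,y)\beta,\qquad e_x\beta=0,\qquad \Lambda_x\alpha=0,\qquad\Lambda_xx=2\alpha.
\]
The grading operator, which acts by $k-2n$ on $H^k(X,\RR)$, belongs to $\mathfrak g$. In the quadratic space it annihilates the summand $H^2(X,\RR)$.

The next result says that $\cO_X$ is atomic with extended Mukai vector $\alpha+r\beta$. Closely related identities are due to Nieper-Wi{\ss}kirchen \cite{NW} and Jiang \cite{Jia}.

\begin{theorem}[{\cite{Mar}, \cite[\S3]{Bec1}, \cite[Theorem 1.2]{Bec2}}]\label{thm:atomic}
Let $X$ be projective. Every element of $\mathfrak g$ which annihilates $\alpha+r\beta$ annihilates $\td_X^{1/2}\in H^*(X,\RR)$.
\end{theorem}

\subsection{Lagrangian fibrations}\label{sec:fib}

\subsubsection{Singular fibres in codimension one}
A Lagrangian fibration $\pi\colon X\to\PP^n$ has connected fibres, and it is equidimensional \cite{Mat00}, hence flat. We need the classification of general singular fibres only in the reduced case. Summaries can be found in \cite[\S2.2]{FWZa} and \cite[\S2.3]{FWZb}.

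\begin{theorem}[{\cite{HO}, \cite[Theorems 5.1.1, 5.2.1 and \S6.2]{Kim}}]\label{thm:fibres}
Let $X$ be projective, and let $\Gamma$ be a component of $\Delta$ over which the general fibre is reduced. Then this fibre has one of the four types in Table \ref{tab:fibres}. Its singular locus has pure dimension $n-1$, with transverse singularity $g=0$, and the local monodromy $T$ is as listed.
\end{theorem}

\begin{table}[ht]
\caption{Reduced singular fibres. Here $\mu$ is the Milnor number of $g$.}\label{tab:fibres}
\begin{tabular}{ccccl}
\toprule
Type & $g(x,y)$ & $\mu$ & $\rk(T-1)$ & $T$\\
\midrule
I & $xy$ & $1$ & $1$ & unipotent\\
II & $y^2-x^3$ & $2$ & $2$ & order $6$, nontrivial eigenvalues $e^{\pm2\pi i/6}$\\
III & $y^2-x^4$ & $3$ & $2$ & order $4$, nontrivial eigenvalues $\pm i$\\
IV & $y^3-x^3$ & $4$ & $2$ & order $3$, nontrivial eigenvalues $e^{\pm2\pi i/3}$\\
\bottomrule
\end{tabular}
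\end{table}

We denote by $\cZ_\Gamma$ the set of components of the singular locus of $\pi^{-1}(\Gamma)$ which dominate $\Gamma$. They have codimension two in $X$. Let $t$ be a local equation of $\Gamma$. Since simple singularities have no moduli, near a general point of $Z\in\cZ_\Gamma$ there are analytic coordinates $(x,y,u_1,\dots,u_{2n-2})$ on $X$ such that
\begin{equation}\label{eq:local}
Z=\{x=y=0\},\qquad t\circ\pi=g(x,y).
\end{equation}

\subsubsection{Reduction to Picard number two}
From now on $\pi$ has a section $s$ with image $P$, and $L=\pi^*c_1(\cO_{\PP^n}(1))$. We have $q(L)=0$ and $q(L,\ell)=1$. Thus $\NS(X)$ contains a class of positive square, and $X$ is projective by Huybrechts' criterion \cite{Huy}.

\begin{lemma}\label{lem:degkappa}
We have $\deg\Delta\le\kappa(\pi)$.
\end{lemma}

\begin{proof}
For a general line $B$, the variety $X_B=\pi^{-1}(B)$ is smooth and its canonical bundle is pulled back from $B$. Suppose that $T_b=1$. By the N\'eron--Ogg--Shafarevich criterion \cite{ST}, the generic fibre of $X_B\to B$ extends to an abelian scheme $\mathcal A$ near $b$. The birational map $X_B\dashrightarrow\mathcal A$ is a morphism there, since the fibres of $\mathcal A$ contain no rational curves. Its ramification divisor is exceptional and is pulled back from $B$, so it is zero. Hence the map is an isomorphism and $b\notin\Delta$.
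\end{proof}

\begin{lemma}\label{lem:deform}
There is a deformation $\pi'\colon X'\to\PP^n$ of $\pi$ and of its section such that $\NS(X')_\QQ=\QQ L\oplus\QQ\ell$ and $\kappa(\pi)\le\kappa(\pi')$.
\end{lemma}

\begin{proof}
The fibration extends to the small deformations of $X$ on which $L$ stays of type $(1,1)$ \cite{Mat16}. The Lagrangian submanifold $P$ extends to those on which $\ell$ stays of type $(1,1)$ \cite{Voi}. Where both conditions hold, the deformation of $P$ is still a section, and at a very general such point the rational N\'eron--Severi group is spanned by $L$ and $\ell$.

Choose small disjoint discs in a general line $B$ around the points of $B\cap\Delta$. Take $\pi'$ very general and close to $\pi$, and a line close to $B$ which is general for $\pi'$. The monodromy of $\pi'$ along the boundary of the displaced disc around $b$ is still $T_b$. It is the product of the local monodromies of $\pi'$ inside the disc. We conclude by the inequality $\rk(TT'-1)\le\rk(T-1)+\rk(T'-1)$.
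\end{proof}

\section{The doubling map}\label{sec:doubling}

In this section we assume that $\NS(X)_\QQ=\QQ L\oplus\QQ\ell$. In Section \ref{sec:formulas} we prove formulas for $r$ and $q(\ell)$. In Section \ref{sec:local} we estimate the contribution of one component of $\Delta$ to these formulas, and in Section \ref{sec:proofproduct} we sum over the components. We put
\[
h=\ell-q(\ell)L,\qquad\text{so that}\qquad q(h,L)=1,\quad q(h,\ell)=0,\quad q(h)=-q(\ell).
\]
An ample class on $X$ has the form $ah+a'L$ with $a>0$. Hence $h$ is $\pi$-ample.

\subsection{Two global formulas}\label{sec:formulas}

\begin{lemma}\label{lem:prime}
For every irreducible hypersurface $\Gamma\subset\PP^n$, the divisor $\pi^*\Gamma$ is reduced and irreducible.
\end{lemma}

\begin{proof}
A prime divisor $Y\subset\pi^{-1}(\Gamma)$ misses the general fibre, so $\int_XY L^nh^{n-1}=0$. By the Fujiki relation this means that $q(Y,L)=0$. Thus $[Y]=cL$, and $c$ is an integer because it is the degree of $Y$ on a line of $P$. Therefore $\cO_X(Y)\cong\pi^*\cO_{\PP^n}(c)$. Since $\pi_*\cO_X=\cO_{\PP^n}$, the divisor $Y$ is the pull-back of a hypersurface, which must be $\Gamma$.
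\end{proof}

In particular Theorem \ref{thm:fibres} applies to all components of $\Delta$, and the critical locus of $\pi$ has codimension at least two. The next statement is a form of the computation of Sawon \cite{Saw08} and Ehrhard.

\begin{proposition}\label{prop:c2}
For a component $\Gamma$ of $\Delta$, let $\mu_\Gamma$ be the Milnor number in Table \ref{tab:fibres} and let $V_\Gamma=\sum_{Z\in\cZ_\Gamma}\vol(Z)$. Then $\sum_\Gamma\mu_\Gamma V_\Gamma\le24r$.
\end{proposition}

\begin{proof}
The symplectic form and $d\pi$ give a complex
\[
0\longrightarrow\pi^*\Omega_{\PP^n}\longrightarrow T_X\longrightarrow\pi^*T_{\PP^n}\longrightarrow0,
\]
which is exact off the critical locus. Let $Z$ be a component of the critical locus of codimension two. Over the two-dimensional regular local ring $\cO_{X,Z}$ the homology has finite length. By the acyclicity lemma it reduces to the cokernel of $d\pi$, whose length we call $\mu_Z$. Taking second Chern characters, we get
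\[
c_2(X)=\sum_Z\mu_Z[Z]-(n+1)L^2 .
\]
By \eqref{eq:norm} and $q(L)=0$, it follows that $24r=\sum_Z\mu_Z\vol(Z)$. All terms are nonnegative.

If $Z\in\cZ_\Gamma$, then $Z\to\Gamma$ is a submersion at a general point. In the coordinates \eqref{eq:local} the cokernel of $d\pi$ is therefore $\cO_X/(\partial_xg,\partial_yg)$, and $\mu_Z=\mu_\Gamma$.
\end{proof}

The section makes the smooth fibres into abelian varieties. Let $\varphi\colon X\dashrightarrow X$ be multiplication by two on these fibres. It has degree $4^n$. Since the section is Lagrangian, over the set $U$ of regular values $(X,\sigma)$ is the quotient of the cotangent bundle $T^*U$ by a family of lattices, with $s$ as zero section. Hence
\begin{equation}\label{eq:scale}
\varphi^*\sigma=2\sigma,\qquad\varphi^*\Theta=4^{n-1}\Theta.
\end{equation}

\begin{lemma}\label{lem:neron}
Let $\Gamma$ be a component of $\Delta$, with local monodromy $T$, and let $k=\rk(T-1)$. Then $\varphi$ is defined at the generic point of $s(\Gamma)$. Moreover $T$ has exactly $2^{2n-k}$ fixed points on the $2$-torsion $A[2]$ of a nearby smooth fibre $A$.
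\end{lemma}

\begin{proof}
We work over the discrete valuation ring $R=\cO_{\PP^n,\Gamma}$. Let $X^{\rm sm}$ be the smooth locus of $X_R$ over $R$, and let $\mathcal N$ be the N\'eron model of the generic fibre \cite{BLR}. The N\'eron property gives a birational morphism $j\colon X^{\rm sm}\to\mathcal N$.

A point of $\mathcal N$ over the algebraic closure of the residue field lifts to the strict henselization of $R$. The generic point of the lift extends to a section of $X_R$ by properness, and this section lies in $X^{\rm sm}$ because $X_R$ is regular. Hence $j$ is surjective. The special fibre of $X^{\rm sm}$ is irreducible by Lemma \ref{lem:prime}, so $j$ contracts no divisor. Thus $j$ is \'etale, and it is an isomorphism. This proves the first claim.

The special fibre $G$ of $\mathcal N$ is a connected commutative algebraic group in characteristic zero, so its geometric points form a divisible group. By \cite[Lemma 2]{ST}, its $2$-power torsion is the group of $T$-invariants of $H_1(A,\ZZ)\otimes\QQ_2/\ZZ_2$. This group is therefore divisible, hence isomorphic to $(\QQ_2/\ZZ_2)^{2n-k}$. The second claim follows.
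\end{proof}

Let $p\colon\widetilde X\to X$ be a projective resolution of the indeterminacy of $\varphi$ which is an isomorphism over the domain of $\varphi$, and put $\psi=\varphi\circ p$. Then $\pi\circ\psi=\pi\circ p$. Write $p_*\psi^*h=ah+a'L$. Restriction to a smooth fibre gives $a=4$. By Lemma \ref{lem:neron}, a general line of $P$ lies in the domain of $\varphi$. It is fixed pointwise by $\varphi$, so $a'=q(h,\ell)=0$. Therefore
\begin{equation}\label{eq:D}
\psi^*h=4p^*h-D
\end{equation}
for a $p$-exceptional $\QQ$-divisor $D$. This is the comparison that underlies Tate's construction of the canonical height.

Let $Z\subset X$ be a subvariety of codimension two. Let $S$ be a general fibre of a local projection of $X$ onto $Z$. It is a smooth surface germ, transverse to $Z$ at a point $z$. The surface $\widetilde S=p^{-1}(S)$ is smooth, so it is obtained from $S$ by blowing up points $z_i$ infinitely near to $z_1=z$. Its exceptional curves $C$ are the components of the fibres over $z$ of the exceptional divisors with centre $Z$. We set
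\[
n_C=\psi^*h\cdot C=-D\cdot C .
\]
We have $n_C\ge0$, since $h$ is $\pi$-ample. Let $F_i$ be the total transform in $\widetilde S$ of the exceptional curve of $z_i$, and let $m_i=-D\cdot F_i$. The $F_i$ form a basis of the group of exceptional divisors, with $F_i\cdot F_j=-\delta_{ij}$. Hence
\begin{equation}\label{eq:mult}
m(Z):=-(D|_{\widetilde S})^2=\sum_im_i^2,\qquad\qquad m_i\ge\sum_{C\subset F_i}n_C .
\end{equation}

\begin{proposition}\label{prop:height}
We have $-12\,q(\ell)=\sum_Zm(Z)\vol(Z)$, where $Z$ runs over the subvarieties of $X$ of codimension two.
\end{proposition}

\begin{proof}
By \eqref{eq:norm} and \eqref{eq:scale},
\[
\int_{\widetilde X}(\psi^*h)^2\,p^*\Theta=4^{1-n}\int_{\widetilde X}\psi^*(h^2\Theta)=4q(h).
\]
By \eqref{eq:D}, the left-hand side equals $16q(h)+\int D^2p^*\Theta$. So $12q(h)=-\int D^2p^*\Theta$.

Let $E$ be a prime $p$-exceptional divisor. If its centre has codimension at least three, then $p^*\Theta$ vanishes on $E$. If its centre $Z$ has codimension two and $E_z$ is a general fibre of $E\to Z$, then
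\begin{equation}\label{eq:fibre}
\int_Ex\,p^*\Theta=(x\cdot E_z)\vol(Z)\qquad\text{for }x\in H^2(E,\RR).
\end{equation}
Apply this with $x=D$ to each component of $D$, and sum.
\end{proof}

\subsection{The contribution of a component of the discriminant}\label{sec:local}

Fix a component $\Gamma$ of $\Delta$, of degree $d$ and with local monodromy $T$, and put $Y=\pi^*\Gamma$. Since $[Y]=dL$, we have
\begin{equation}\label{eq:d}
\int_Yh\,\Theta=d .
\end{equation}

\begin{definition}
A prime divisor $E\subset\widetilde X$ has \emph{weight} $w$ if $\psi(E)=Y$ and $\psi$ has ramification index $w$ along $E$. We write $f_E$ for the degree of $E\to Y$, and we put
\[
\delta(E)=\int_E\psi^*h\;p^*\Theta,\qquad\qquad\delta_w=\sum_{E\text{ of weight }w}\delta(E).
\]
An exceptional curve $C\subset\widetilde S$ has weight $w$ if it is a component of $E_z$ for a divisor $E$ of weight $w$.
\end{definition}

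\begin{lemma}\label{lem:weight}
Let $N_w$ be the number of orbits of length $w$ of $T$ on $A[2]$.
\begin{enumerate}
\item We have $\delta_w=4^{1-n}N_w\,d$.
\item A divisor $E$ of weight $w\ge2$ is $p$-exceptional, and its centre $Z$ belongs to $\cZ_\Gamma$ and has $\vol(Z)>0$. Its log discrepancy over $X$ and its multiplicity in $p^*Y$ are both equal to $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:scale} and \eqref{eq:d} we have $\delta(E)=4^{1-n}f_E\,d$. Take a general $b\in\Gamma$, and a small punctured disc transverse to $Y$ at a general point close to $s(b)$. Its preimage under $\psi$ has $f_E$ connected components of degree $w$ for each $E$ of weight $w$. Near $s(b)$ the complement of $Y$ is homotopy equivalent to a circle, and $\psi$ is a finite \'etale cover of it. The image under $s$ of a meridian of $\Gamma$ also generates its fundamental group. Over this loop the cover is $A[2]$ with monodromy $T$. Hence $\sum f_E=N_w$, where the sum is over the divisors of weight $w$. This proves (1).

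The divisor $Y$ is reduced and $\psi^*Y=p^*Y$, so $E$ has multiplicity $w$ in $p^*Y$. Since $\psi^*\sigma^n=2^np^*\sigma^n$, the form $p^*\sigma^n$ vanishes along $E$ to order $w-1$. So the log discrepancy is $w$, and $E$ is exceptional when $w\ge2$. As $\delta(E)>0$, the centre $Z$ has codimension two and positive volume. It dominates $\Gamma$ because $E$ does. If $Y$ were smooth at the generic point of $Z$, the log discrepancy of $E$ would exceed its multiplicity in $p^*Y$. Hence $Z\in\cZ_\Gamma$.
\end{proof}

\begin{lemma}\label{lem:orbits}
In type {\rm I} we have $\delta_2=d$. In types {\rm II} and {\rm IV} we have $\delta_3=d$. In type {\rm III} we have either $\delta_2=3d/2$, or $\delta_2=\delta_4=d/2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:neron}, $T$ moves $2\cdot4^{n-1}$ points of $A[2]$ in type I, and $3\cdot4^{n-1}$ points in the other types.

In type I we have $(T-1)^2=0$, so $T^2=1$ on $A[2]$ and $N_2=4^{n-1}$. In types II and IV, the characteristic polynomial of $T$ on $A[2]$ is $(\lambda+1)^{2n-2}(\lambda^2+\lambda+1)$ and the fixed space has dimension $2n-2$. So $T^3=1$ on $A[2]$ and $N_3=4^{n-1}$.

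In type III, the operator $T-1$ on $A[2]$ is nilpotent of rank two. Hence $T^2-1=(T-1)^2$ has rank zero or one. In the first case $N_2=\frac32\cdot4^{n-1}$. In the second case $T^2$ has $2\cdot4^{n-1}$ fixed points, so $N_2=N_4=\frac12\cdot4^{n-1}$. We conclude by Lemma \ref{lem:weight}(1).
\end{proof}

\begin{lemma}\label{lem:III}
Assume that $\Gamma$ has type {\rm III}. If $C$ is a curve of weight $w\ge2$ over $Z\in\cZ_\Gamma$, then $n_C\ge d/(2V_\Gamma)$.
\end{lemma}

\begin{proof}
Let $E$ be the divisor of weight $w$ corresponding to $C$. Take a resolution $Y'\to Y$ and a smooth model $E'$ of $E$ on which $\psi$ lifts to a morphism $\psi'\colon E'\to Y'$. The general fibre of $E'\to Z$ is still $E_z$. It consists of $c\ge1$ numerically equivalent curves, one of which is $C$. As in \eqref{eq:fibre}, every $x\in H^2(Y',\RR)$ satisfies
\[
f_E\int_{Y'}x\,\Theta=4^{n-1}c\,\vol(Z)\,(\psi'^*x\cdot C).
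\]
The divisor $Y$ has two local branches along $Z$. So there is a prime divisor $Z'\subset Y'$ which maps onto $Z$ with degree one or two, and $0<\int_{Z'}\Theta\le2\vol(Z)$. With $x=[Z']$, the formula shows that the integer $\psi'^*Z'\cdot C$ is positive. Comparing with $x=h$ and using \eqref{eq:d}, we get
\[
n_C=\frac{d\,(\psi'^*Z'\cdot C)}{\int_{Z'}\Theta}\ge\frac d{2\vol(Z)}\ge\frac d{2V_\Gamma}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Let $M_\Gamma=\sum_{Z\in\cZ_\Gamma}m(Z)\vol(Z)$ and $k=\rk(T-1)$. Then $\mu_\Gamma V_\Gamma M_\Gamma\ge k^2d^2$.
\end{proposition}

\begin{proof}
For each $Z\in\cZ_\Gamma$ we take for $S$ a general surface $\{u=\text{constant}\}$ in the coordinates \eqref{eq:local}. By Lemma \ref{lem:weight}(2), a curve $C$ of weight $w\ge2$ has log discrepancy $w$ over $S$, and $\ord_Cg=w$. By \eqref{eq:fibre},
\begin{equation}\label{eq:deltaw}
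\delta_w=\sum_{Z\in\cZ_\Gamma}\vol(Z)\sum_{C\text{ of weight }w}n_C\qquad(w\ge2).
\end{equation}
Every exceptional curve lies in $F_1$. So \eqref{eq:mult}, \eqref{eq:deltaw} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:first}
V_\Gamma\sum_Zm_1^2\vol(Z)\ge\Big(\sum_Zm_1\vol(Z)\Big)^2\ge\Big(\sum_{w\ge2}\delta_w\Big)^2 .
\end{equation}
By Lemma \ref{lem:orbits}, $\mu_\Gamma V_\Gamma M_\Gamma$ is then at least $d^2$ in type I and at least $4d^2$ in type IV. It is at least $27d^2/4$ in type III with $\delta_2=3d/2$. These cases are settled.

In the two remaining cases $g$ is $y^2-x^3$ or $y^2-x^4$. After blowing up $z_1$, the strict transform of $\{g=0\}$ meets the exceptional curve in a single point, which we call $z_2$. A curve of log discrepancy three is obtained by blowing up a point of the first exceptional curve. A curve of log discrepancy four is obtained by blowing up a point of a curve of log discrepancy three, away from the first exceptional curve. In both cases the curve has multiplicity one in $F_1$, so $g$ has order two along it unless it lies over $z_2$. Hence all curves of weight three or four lie in $F_2$. Setting $m_2=0$ when $z_2$ is not blown up, we get as before
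\begin{equation}\label{eq:second}
V_\Gamma\sum_Zm_2^2\vol(Z)\ge(\delta_3+\delta_4)^2 .
\end{equation}
In type II, \eqref{eq:first} and \eqref{eq:second} give $\mu_\Gamma V_\Gamma M_\Gamma\ge2(d^2+d^2)=4d^2$.

Consider finally type III with $\delta_2=\delta_4=d/2$. Each curve $C$ of weight four is the exceptional curve of its own point $z_i$, different from $z_1$ and $z_2$, and $m_i\ge n_C$. By Lemma \ref{lem:III} and \eqref{eq:deltaw}, these points contribute to $V_\Gamma M_\Gamma$ at least
\[
V_\Gamma\sum_Z\vol(Z)\sum_{C\text{ of weight }4}n_C^2\ge\frac d2\,\delta_4=\frac{d^2}4 .
\]
Together with \eqref{eq:first} and \eqref{eq:second}, this gives $\mu_\Gamma V_\Gamma M_\Gamma\ge3\left(1+\frac14+\frac14\right)d^2>4d^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}}\label{sec:proofproduct}

\begin{proof}
The numbers $r$ and $q(\ell)$ do not change under the deformation of Lemma \ref{lem:deform}, so we may assume that $\NS(X)_\QQ=\QQ L\oplus\QQ\ell$. We have $\kappa(\pi)=\sum_\Gamma k_\Gamma\deg\Gamma$, where $k_\Gamma$ is the rank of $T-1$ along $\Gamma$. By Proposition \ref{prop:local} and the Cauchy--Schwarz inequality,
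\[
\kappa(\pi)^2\le\Big(\sum_\Gamma\sqrt{\mu_\Gamma V_\Gamma M_\Gamma}\Big)^2\le\Big(\sum_\Gamma\mu_\Gamma V_\Gamma\Big)\Big(\sum_\Gamma M_\Gamma\Big).
\]
The first factor is at most $24r$ by Proposition \ref{prop:c2}. The second is at most $-12q(\ell)$ by Proposition \ref{prop:height}, all of whose terms are nonnegative.
\end{proof}

\section{The class of the section}\label{sec:class}

We now drop the assumption on the Picard number. In Section \ref{sec:gamma} we study a family of classes in $H^{2n}(X,\RR)$, of the kind that occurs in Song's conjecture \cite{Obe}. In Section \ref{sec:proofmain} we compare one of them with $[P]$. For an earlier use of the Hodge theory of the middle cohomology to constrain $q(\ell)$, see Hassett--Tschinkel \cite{HT}.

\subsection{Classes in the middle cohomology}\label{sec:gamma}

\begin{definition}
For $y\in H^2(X,\RR)$ with $q(y)=-2r$, we denote by $\gamma_y$ the component of $e^y\td_X^{1/2}$ in $H^{2n}(X,\RR)$.
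\end{definition}

\begin{proposition}\label{prop:gamma}
Let $y,y'\in H^2(X,\RR)$ satisfy $q(y)=q(y')=-2r$. Then:
\begin{enumerate}
\item $x\,\gamma_y=0$ for every $x\in H^2(X,\RR)$ orthogonal to $y$;
\item $\int_X\gamma_y\gamma_{y'}=\mathrm{RR}(q(y+y'))$, and $\int_X\gamma_y^2=(-1)^n(n+1)$;
\item $\int_X\gamma_y\,[P]=\binom{q(y,\ell)+(n-1)/2}{n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In $\RR\alpha\oplus H^2(X,\RR)\oplus\RR\beta$ we have
\[
\exp(e_y)(\alpha+r\beta)=\alpha+y+\Big(\frac{q(y)}2+r\Big)\beta=\alpha+y,\qquad\exp(-\Lambda_y/2)(\alpha+y)=y .
\]
By Theorem \ref{thm:atomic}, the class $\gamma=\exp(-\Lambda_y/2)(e^y\td_X^{1/2})$ is annihilated by every element of $\mathfrak g$ which annihilates the vector $y$. The grading operator is such an element, so $\gamma\in H^{2n}(X,\RR)$. Since $\Lambda_y$ lowers the degree, the class $e^y\td_X^{1/2}=\exp(\Lambda_y/2)\gamma$ has no component of degree greater than $2n$, and $\gamma=\gamma_y$. The operators $e_x$ with $q(x,y)=0$ also annihilate the vector $y$. This proves (1).

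For degree reasons, we now have
\[
\int_X\gamma_y\gamma_{y'}=\int_Xe^y\td_X^{1/2}\cdot e^{y'}\td_X^{1/2}=\mathrm{RR}(q(y+y')).
\]
As $\td_X^{1/2}$ has components only in degrees divisible by four, $\gamma_{-y}=(-1)^n\gamma_y$. Taking $y'=-y$ completes the proof of (2).

The normal bundle of $P$ is $\Omega_P$. If $\xi$ is the hyperplane class of $P$, it follows that $\td_X^{1/2}|_P=e^{-(n+1)\xi/2}\td_P$. Moreover $y|_P=q(y,\ell)\xi$. Now (3) follows from the identity $\int_Pe^{a\xi}\td_P=\binom{a+n}{n}$, which holds for all real $a$.
\end{proof}

\begin{lemma}\label{lem:HR}
Assume that $q(\ell)<0$. Let $W\subset H^{2n}(X,\RR)$ be the space of classes whose product with every $x\in\ell^\perp\subset H^2(X,\RR)$ is zero. Then $\langle v,v'\rangle=(-1)^n\int_Xvv'$ is positive definite on $W$.
\end{lemma}

\begin{proof}
The classes in $W$ are annihilated by $\sigma$ and $\bar\sigma$. Multiplication by $\sigma$ is injective on $H^{i,j}(X)$ for $i<n$, because $\sigma^{n-i}\colon\Omega_X^i\to\Omega_X^{2n-i}$ is an isomorphism. Hence $W\subset H^{n,n}(X,\RR)$.

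Every class $\omega$ in the positive cone of $H^{1,1}(X,\RR)$ satisfies hard Lefschetz. So the kernels of multiplication by $\omega$ on $H^{n,n}(X,\RR)$ form a vector bundle over this connected cone, and $\langle\ ,\ \rangle$ is nondegenerate on its fibres. The form is positive definite when $\omega$ is K\"ahler, by the Hodge--Riemann relations, and therefore for every $\omega$. The class $h=\ell-q(\ell)L$ lies in the positive cone and is orthogonal to $\ell$. Thus $W$ is contained in the fibre over $h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

\begin{proof}
The first inequality is Lemma \ref{lem:degkappa}. For the second we may assume that $\kappa(\pi)>0$. By Theorem \ref{thm:product} we then have $q(\ell)<0$ and
\[
\kappa(\pi)\le12\tau,\qquad\text{where }\tau=\sqrt{-2r\,q(\ell)} .
\]
Put $y_0=(2r/\tau)\,\ell$, so that $q(y_0)=-2r$ and $q(y_0,\ell)=-\tau$. The class $\gamma_{y_0}$ lies in $W$ by Proposition \ref{prop:gamma}(1). So does $[P]$, because the classes in $\ell^\perp$ restrict to zero on $P$. We have $\int_X[P]^2=\int_Pc_n(\Omega_P)=(-1)^n(n+1)$. Together with Proposition \ref{prop:gamma}, this gives
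\[
\langle[P],[P]\rangle=\langle\gamma_{y_0},\gamma_{y_0}\rangle=n+1,\qquad\langle\gamma_{y_0},[P]\rangle=\int_X\gamma_{-y_0}[P]=\binom{\tau+(n-1)/2}{n}.
\]
By Lemma \ref{lem:HR} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\binom{\tau+(n-1)/2}{n}\le n+1=\binom{n+1}{n}.
\end{equation}
The polynomial $\binom an$ is strictly increasing for $a\ge n-1$. Hence $\tau+(n-1)/2\le n+1$, that is, $\tau\le(n+3)/2$. We conclude that $\kappa(\pi)\le6(n+3)$.
\end{proof}

\section{Applications}\label{sec:app}

We first look at the two known infinite series of IHS manifolds, and then at the case of equality. The following standard example shows that Theorem \ref{thm:main} is optimal for every $n$.

\begin{example}
Let $(S,H)$ be a very general polarized K3 surface with $H$ primitive and $H^2=2n-2$. All curves in $|H|\cong\PP^n$ are integral. Their compactified Jacobians of degree zero form an IHS manifold of K3$^{[n]}$ type, with a Lagrangian fibration over $|H|$. The structure sheaves of the curves give a section. A general pencil in $|H|$ has $2n-2$ base points, and its singular members have one node. Computing the Euler characteristic of the blow-up of the base points in two ways, we get
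\[
24+(2n-2)=2(2-2n)+\deg\Delta .
\]
Hence $\deg\Delta=\kappa(\pi)=6(n+3)$.
\end{example}

\begin{corollary}
If $X$ is of generalized Kummer type and $\pi\colon X\to\PP^n$ is a Lagrangian fibration with a section, then $\deg\Delta\le\kappa(\pi)\le6(n+1)$.
\end{corollary}

\begin{proof}
In this case $r_X=(n+1)/4$ by \cite{Bec1}, and $q(\ell)=-(n+1)/2$ by \cite{Nan}. Apply Theorem \ref{thm:product} and Lemma \ref{lem:degkappa}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:equality}}\label{sec:proofequality}

\begin{proof}
We keep the notation of Section \ref{sec:proofmain}. If $\kappa(\pi)=6(n+3)$, then $\tau=(n+3)/2$ and $y_0=\epsilon\ell$, and \eqref{eq:CS} is an equality. So $\gamma_{y_0}-[P]\in W$ has square zero. By Lemma \ref{lem:HR} we get $[P]=\gamma_{y_0}$, which is the first claim.

Let $y\in H^2(X,\RR)$ be any class with $q(y)=-2r$, and put $Q=q(y+y_0)=-4r+2\epsilon\,q(y,\ell)$. Then $q(y,\ell)=Q/(2\epsilon)+(n+3)/2$. By Proposition \ref{prop:gamma}(2) and (3),
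\[
\mathrm{RR}(Q)=\int_X\gamma_y\gamma_{y_0}=\int_X\gamma_y[P]=\binom{Q/(2\epsilon)+n+1}{n}.
\]
As $y$ varies, $Q$ takes infinitely many values. So this is an identity of polynomials in $Q$, and the second claim follows from the Hirzebruch--Riemann--Roch theorem.
\end{proof}

\end{document}
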